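\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[authoryear,round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}
\title{Strategic Silence:\\ Network Diameter and the Aggregation of Information}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Forward-looking agents who repeatedly observe their neighbors' actions may settle on the wrong one. Mossel, Sly, and Tamuz (2015) asked which networks allow this to happen. We answer their question for undirected networks. With atomless private beliefs, a large diameter guarantees learning with high probability in every equilibrium, whatever the degrees. In particular, agents learn almost surely on every infinite, connected, locally finite network. Conversely, for suitable signals and patient agents, every large network of bounded diameter has an equilibrium in which the probability of an incorrect consensus is bounded away from zero. Finally, we show that on stars the failure also occurs in a perfect Bayesian equilibrium.
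\end{abstract}

\section{Introduction}\label{sec:intro}
A group fails to aggregate information when its members settle on a mistaken choice that their combined evidence would have overturned. Consider physicians who choose repeatedly between two treatments and see what their colleagues prescribe. Each has little evidence of her own, but the profession as a whole has more than enough to identify the better treatment. Which patterns of observation ensure that it does so?

If agents are myopic and observation is mutual, size alone suffices, provided that private beliefs are atomless \citep{MST2014}. One might expect a closely connected group to do especially well, since news reaches all of its members quickly.

Speed has a second effect when agents look ahead. An agent who expects valuable news soon will ignore her own evidence if acting on it would cost her that news. In a closely connected group, almost everyone can be kept silent in this way until a handful of signals has produced a herd. An agent far from the source of the news will not wait so long.

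We study these effects in the model of \citet{MST2015}. Each agent receives one private signal about a binary state, guesses the state at every date, observes her neighbors' guesses, and discounts future payoffs. For undirected networks, \citet{MST2015} prove learning in every equilibrium under a bound on degrees. They also construct a particular family of networks with unbounded degrees on which learning can fail. They leave open the characterization of the networks that admit such failures, and ask in particular for a geometric description of the infinite networks on which agents learn almost surely (Section~8.2 of the arXiv version).

We settle both questions for undirected networks. Our first result is that a large diameter guarantees learning in every equilibrium, with no restriction on degrees. Hence there is no infinite undirected network in this model on which learning fails.

Our second result is the converse. For every bound on the diameter, there are a private experiment and a discount factor such that \emph{every} sufficiently large network satisfying the bound has an equilibrium in which a committee of fixed size starts an incorrect herd with probability bounded away from zero. A sequence of growing networks therefore guarantees learning if and only if its diameter diverges.

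Like \citet{MST2015}, we state the characterization for Nash equilibria. They could not determine whether the equilibrium in their undirected example is perfect Bayesian, and suggested that it may rest on a threat that would not be carried out. Our last result shows that such threats are not needed for learning to fail: it fails in a perfect Bayesian equilibrium on large stars.

We do not characterize general directed networks. Our positive result does extend to the locally connected directed networks of \citet{MST2015}, and shows that their degree bound can be dropped for infinite networks of that kind as well.

\paragraph{Related literature}
Incorrect herds were first studied with agents who act once \citep{Banerjee1992,BHW1992,SS2000}. For repeated actions on a network, \citet{GK2003} and \citet{RSV2009} show that neighbors can disagree in the limit only when they are indifferent. \citet{MST2014,MST2015} use atomless beliefs to obtain full agreement. Our Lemma~\ref{lem:agreement} is a version of their agreement theorem.

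The closest predecessor is \citet{MST2015}. We borrow their method of examining a worst case in a compact set of local limits. Their limits record entire neighborhoods, which requires bounded degrees, and they minimize the probability of learning. We record only beliefs and actions along one shortest path, and minimize the strength of the most extreme belief. \citet{MMST2020} observe that a herd is nearly independent of most private signals and must therefore be as reliable as the strongest of them, a property that \citet{LS2015} call information diffusion. This yields learning when signals are unbounded. We apply their observation to the endogenous beliefs of distant agents.

Our negative results also build on \citet{MST2015}. Their ``mad king'' example introduces the threat of withholding information and the use of two successive messages, and they too complete prescribed opening moves to an equilibrium. \citet{LW2026} prove a folk theorem for the payoffs of many patient agents whose actions are public. There, agents are deterred from acting on their signals by the threat that others will delay doing so. We study limiting actions on arbitrary networks of bounded diameter, where an intermediary can conceal what she has seen. We deter concealment by costly signaling in the sense of \citet{Spence1973}.

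\paragraph{Organization}
Section~\ref{sec:model} sets up the game. Section~\ref{sec:large} treats networks of large diameter and Section~\ref{sec:small} those of bounded diameter. Section~\ref{sec:perfect} considers perfection, and Section~\ref{sec:conclusion} lists what remains open. Proofs are collected in the appendix.

\section{Model}\label{sec:model}
The state $\theta\in\{-1,1\}$ is uniformly distributed. A \emph{network} is a connected undirected graph $G$, finite or infinite, in which every agent has finitely many neighbors. Its \emph{diameter} is the supremum of the distances between agents. An infinite network thus has infinite diameter.

A \emph{private experiment} is a pair of mutually absolutely continuous laws $F_1,F_{-1}$. Given $\theta$, agents receive independent signals $s_i$ with law $F_\theta$. We assume throughout that the log-likelihood ratio
\[
\xi_i=\log\frac{dF_1}{dF_{-1}}(s_i)
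\]
has an atomless distribution. It may be bounded.

At each date $t=0,1,\ldots$, agents simultaneously choose actions $a_i(t)\in\{-1,1\}$. An agent knows her signal and the earlier actions of herself and her neighbors, and may randomize privately. She minimizes the expectation of her \emph{loss},
\begin{equation}\label{eq:loss}
(1-\delta)\sum_{t\ge0}\delta^t\,\ind\{a_i(t)\ne\theta\},
\end{equation}
where $\delta\in(0,1)$. Losses are not observed. The network, the experiment, and $\delta$ are commonly known. Unless we say otherwise, an equilibrium is a Nash equilibrium. Equilibria exist \citep{MST2015}.

\subsection{Consensus and learning}
Let $X_i(t)\in[-1,1]$ be the expectation of $\theta$ given agent $i$'s information at date $t$. We call it her \emph{belief}. Beliefs are bounded martingales and converge to limits $X_i$. In equilibrium all the $X_i$ have the same sign $A\in\{-1,0,1\}$, and when $A\ne0$ every agent eventually plays $A$ (Lemma~\ref{lem:agreement}). We call $A$ the \emph{consensus}. The outcome we study is the \emph{learning event}
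\[
\mathcal L=\{\text{for every }i,\ a_i(t)=\theta\text{ for all sufficiently large }t\}.
\]
A sequence of networks $(G_n)$ \emph{guarantees learning} if $\PP(\mathcal L)\to1$ for every private experiment, every discount factor, and every choice of equilibria on the $G_n$.

\section{Learning with a large diameter}\label{sec:large}
We begin with the positive result.

\begin{theorem}\label{thm:large}
Fix a private experiment and a discount factor. For every $\varepsilon>0$ there is a $D$ such that $\PP(\mathcal L)\ge1-\varepsilon$ in every equilibrium on every network of diameter at least $D$. In particular, $\PP(\mathcal L)=1$ in every equilibrium on every infinite network.
\end{theorem}

For the idea, consider agents spaced far apart on a long shortest path. At a fixed date their beliefs are independent given the state, so the consensus is nearly independent of most of these beliefs. Yet each of the agents eventually follows the consensus. It must then carry at least as much evidence as the strongest belief such an agent can hold.

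The evidence carried by the consensus is also the average limiting belief of any agent who follows it. Limiting beliefs have no atoms short of certainty, so her strongest belief strictly exceeds this average unless the consensus is always correct. Her strongest belief is therefore stronger than that of agents far along the path. A compactness argument produces an agent whose strongest belief is as weak as possible, and for her this cannot hold.

The argument never uses the number of an agent's neighbors. For impatient agents a large degree is itself enough, because first actions must be informative. This extends the myopic theorem of \citet{MST2014} to an explicit range of discount factors.

\begin{corollary}\label{cor:impatient}
Suppose $\delta$ is smaller than the total variation distance between $F_1$ and $F_{-1}$. Then $\PP(\mathcal L)\to1$ as the number of agents grows, uniformly over networks and equilibria.
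\end{corollary}

Appendix~\ref{app:directed} extends Theorem~\ref{thm:large} to locally connected directed networks.

\section{Herding with a bounded diameter}\label{sec:small}
Can some other feature of a network substitute for a large diameter? In this section we show that none can.

We use the following experiment, denoted $\mathcal E_\eta$. Each agent observes an accuracy $Q_i$, uniform on $[2/3-\eta,2/3+\eta]$ and independent of the state, and a recommendation $\sigma_i\in\{-1,1\}$ that equals $\theta$ with probability $Q_i$. The private beliefs are atomless. To someone who does not know $Q_i$, a recommendation carries odds of two to one.

\begin{theorem}\label{thm:small}
For every $D\ge1$ there are $\eta>0$ and $\delta_0<1$ with the following property. Under $\mathcal E_\eta$ and any fixed $\delta\in(\delta_0,1)$, every network of diameter at most $D$ with sufficiently many agents has an equilibrium in which, with probability at least $3^{-(2D+6)}$, all agents eventually take the wrong action.
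\end{theorem}

Theorem~\ref{thm:large}, together with Theorem~\ref{thm:small} applied along a subsequence of bounded diameter, gives the characterization.

\begin{corollary}\label{cor:iff}
A sequence of finite networks whose sizes tend to infinity guarantees learning if and only if its diameters tend to infinity.
\end{corollary}

In the equilibrium of Theorem~\ref{thm:small}, a committee of $2D+6$ agents votes by playing its recommendations. Everyone else alternates between the two actions, which reveals nothing. If the vote has a majority, the agents who learn this stop alternating, their neighbors follow, and a herd forms. If the vote is tied, everyone alternates until a distant date $T$. Many agents then reveal their recommendations, and everyone learns the state with high probability. An agent who stops alternating on her own initiative makes her neighbors herd, and so forfeits this information.

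The difficulty is that an intermediary who knows the result may keep alternating. Agents who depend on her would conclude that the vote was tied, and could reveal their signals to her at date $T$. Waiting must be cheap enough for agents who face a tie, and too expensive for those who know the result. These requirements can conflict, because an agent whose signal opposes a margin of two is about as uncertain as one who faces a tie.

We resolve the conflict through the location of the committee. Every large network of bounded diameter contains a committee such that each nonmember is of one of two kinds. An \emph{inner} agent can keep the result from only a bounded number of others. An \emph{outer} agent learns which side won but not the margin, and so is more confident than a margin of two would make her. Table~\ref{tab:losses} gives the resulting losses for patient agents, where $\beta$ is a small constant and $\eta\le\beta/4$. Waiting is preferred exactly when the vote is tied.

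\begin{table}[ht]
\centering
\begin{tabular}{lcc}\toprule
Situation & Loss from stopping & Loss from waiting\\\midrule
Tie, any agent & $\ge1/3-\eta$ & $1/3-\beta$\\
Majority, committee member & $\le1/4$ & $\ge1/3-\beta$\\
Majority, inner nonmember & $\le1/3+2\eta$ & $\ge1/3+2\beta$\\
Majority, outer agent & $\le1/3-2\beta$ & $\ge1/3-\beta$\\\bottomrule
\end{tabular}
\caption{Expected losses in the limit as $\delta\to1$}\label{tab:losses}
\end{table}

\section{Herding with credible threats}\label{sec:perfect}
In the preceding construction, agents who observe a deviation play a constant action, whether or not this is optimal. On a star, silence can be sustained by sequentially rational behavior. By a perfect Bayesian equilibrium we mean strategies and beliefs such that play is optimal at every history and beliefs follow Bayes' rule wherever it applies.

\begin{proposition}\label{prop:star}
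For every $\delta$ sufficiently close to one there is an $\eta>0$ such that, under $\mathcal E_\eta$, every star with at least eight leaves has a perfect Bayesian equilibrium in which all agents eventually play the majority recommendation of nine fixed agents.
\end{proposition}

Here the center always takes the action he considers more likely to be correct. A leaf who speaks out of turn is believed to hold the opposite of the recommendation she expresses. This shifts the center's decision threshold against her own evidence, and makes his later actions less useful to her. A patient leaf therefore stays silent.

\section{Conclusion}\label{sec:conclusion}
On undirected networks, diameter determines whether strategic agents are sure to learn. Distant agents form independent beliefs before they can hear from one another, and a consensus that overrides all of these beliefs must be correct. When everyone is close, the prospect of news can keep all but a small committee silent. Two questions remain open: the characterization for general directed networks, and whether every sequence of networks of bounded diameter admits a failure of learning in perfect Bayesian equilibrium.

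\clearpage
\appendix
\begin{center}\Large\textbf{Appendix}\end{center}

\section{Equilibrium beliefs and agreement}\label{app:beliefs}
Write $\PP_\theta$ for probability conditional on the state, and set
\[
Z_i(t)=\log\frac{1+X_i(t)}{1-X_i(t)},\qquad
\omega(r)=\max_\theta\,\sup_{z\in\mathbb R}\PP_\theta(|\xi_i-z|<r).
\]
Since $\xi_i$ is atomless, $\omega(r)\to0$ as $r\to0$. Let $\mathcal G_i(t)$ be the $\sigma$-field generated by $i$'s beliefs and actions through date $t$ and her neighbors' actions before $t$.

\begin{lemma}\label{lem:properties}
Every equilibrium has the following properties.
\begin{enumerate}[label=(\alph*)]
\item $X_i(t)=\EE[\theta\mid\mathcal G_i(t)]$.
\item $\sum_t\EE\bigl[|X_i(t)|-a_i(t)X_i(t)\bigr]\le\delta/(1-\delta)^2$.
\item The date-$t$ beliefs of agents at pairwise distances greater than $2t$ are independent given $\theta$.
\item For all $\alpha\in\{-1,1\}^t$, $z\in\mathbb R$, and $r>0$,
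\[
\PP\bigl((a_i(0),\ldots,a_i(t-1))=\alpha,\ |Z_i(t)-z|<r\bigr)\le\omega(r).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the tower property. For (b), let $m_t=\EE|X_i(t)|$, which is nondecreasing and at most one, and let $u_t=\EE[\theta a_i(t)]=\EE[X_i(t)a_i(t)]\le m_t$. The agent could play her date-$t$ best guess from $t$ on, so $\sum_{j\ge0}\delta^j(u_{t+j}-m_t)\ge0$. Hence
\[
m_t-u_t\le\sum_{j\ge1}\delta^j(m_{t+j}-m_t).
\]
Summing over $t$ gives at most $\sum_jj\delta^j=\delta/(1-\delta)^2$.

By induction, $X_i(t)$ and $a_i(t)$ are functions of the signals and randomizations of agents within distance $t$ of $i$. This gives (c).

For (d), let $H$ be the history of her neighbors' actions before $t$ that would result if $i$ played $\alpha$. Given $\theta$, it is independent of her signal and randomization. Let $Y=\log[\PP_1(H=h)/\PP_{-1}(H=h)]$, evaluated at $h=H$. Whether she actually plays $\alpha$ is determined by $H$, her signal, and her randomization. When she does, she observes $H$, and Bayes' rule gives $Z_i(t)=\xi_i+Y$. The probability in (d) is thus at most $\PP(|\xi_i+Y-z|<r)\le\omega(r)$.
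\end{proof}

We state the agreement result in terms of these properties alone, so that it also applies to limits of equilibria.

\begin{lemma}\label{lem:agreement}
Suppose that processes $(X_i(t),a_i(t))$, indexed by the vertices of a network, satisfy (a), (b), and (d). Then the limits $X_i$ almost surely have a common sign $A$, and on $\{A\ne0\}$ each $a_i(t)$ eventually equals $A$. Moreover, $X_i$ has no atom in $(-1,0)\cup(0,1)$, and $\PP(\mathcal L)\ge\EE|X_i|$.
\end{lemma}

\begin{proof}
By (a), $X_i(t)\to X_i=\EE[\theta\mid\mathcal G_i(\infty)]$. Let $Z_i=\lim_tZ_i(t)$. By (b), the nonnegative terms $|X_i(t)|-a_i(t)X_i(t)$ tend to zero almost surely. So $a_i(t)$ converges to $A_i=\sgn X_i$ whenever $X_i\ne0$.

Fix an infinite action sequence and $z\in\mathbb R$. By (d) and Fatou's lemma, the probability that $i$ plays this sequence and $Z_i=z$ is at most $\omega(r)$ for every $r$, and so is zero. There are countably many convergent action sequences. Hence
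\[
\PP(a_i(t)\text{ converges and }Z_i=z)=0.
\]
For $z\ne0$ this excludes atoms. For $z=0$ it shows that $a_i(t)$ does not converge when $X_i=0$. Thus $A_i$ is almost surely a function of $i$'s actions.

If $j$ observes $i$, it follows that
\begin{equation}\label{eq:imitation}
\EE|X_j|\ge\EE[X_jA_i]=\EE[\theta A_i]=\EE|X_i|.
\end{equation}
Observation is mutual, so equality holds, and $A_j\ne0$ implies $A_i=A_j$. Exchanging $i$ and $j$ gives $A_i=A_j$, and connectedness gives a common $A$. Finally, $\PP(\mathcal L)\ge\PP(A=\theta)\ge\EE[\theta A]=\EE|X_i|$.
\end{proof}

\section{Proof of the learning theorem}\label{app:large}
\subsection{Limits along a path}
Consider probability laws of $\bigl(\theta,(X_i(t),a_i(t))_{i,t\ge0}\bigr)$, with $X_i(t)\in[-1,1]$ and $a_i(t)\in\{-1,1\}$. They form a compact metrizable space under weak convergence. Let $\mathcal C$ be the set of laws under which $\theta$ is uniform and (a)--(d) hold on the half-line $0,1,2,\ldots$.

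The set $\mathcal C$ is closed. Indeed, (a) says that $\EE[(\theta-X_i(t))\varphi]=0$ for every continuous function $\varphi$ of the finitely many variables generating $\mathcal G_i(t)$. Property (b) bounds every partial sum of expectations of nonnegative continuous functions. Property (c) says that certain finite-dimensional conditional laws are products, and (d) gives upper bounds on the probabilities of open sets. Each of these conditions survives weak limits. The set $\mathcal C$ is also preserved by the shift that deletes agent $0$ and renumbers the others, using the tower property for (a).

For $P\in\mathcal C$, define
\[
M_+(P)=\esssup X_0,\qquad M_-(P)=\esssup(-X_0),\qquad m(P)=\min\{M_+(P),M_-(P)\}.
\]
By the martingale property, $M_\pm(P)=\sup_t\esssup(\pm X_0(t))$. The set of laws with $P(\pm X_0(t)>x)>0$ is open. Hence $M_+$, $M_-$, and $m$ are lower semicontinuous.

\begin{lemma}\label{lem:distant}
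Under every $P\in\mathcal C$, the consensus is almost surely nonzero and takes both signs with positive probability. Moreover, there is a $P'\in\mathcal C$ with
\[
\EE_P[X_0\mid A=1]\ge M_-(P'),\qquad \EE_P[-X_0\mid A=-1]\ge M_+(P').
\]
\end{lemma}

\begin{proof}
Choose $i_1<i_2<\cdots$, with gaps tending to infinity, such that the shifts of $P$ by $i_n$ converge to some $P'\in\mathcal C$. Fix a date $t$, a continuous $\varphi\ge0$, and $\alpha\in\{-1,0,1\}$. Write $\varphi_n=\varphi(X_{i_n}(t))$ and $p_\pm=P(A=\alpha\mid\theta=\pm1)$.

After finitely many terms are discarded, the $\varphi_n$ are bounded and independent given $\theta$. By Bessel's inequality, their conditional covariances with $\ind\{A=\alpha\}$ tend to zero. Using (a) under $P'$, we obtain
\[
\EE_P\bigl[\theta\,\ind\{A=\alpha\}\varphi_n\bigr]\longrightarrow
\tfrac12\,\EE_{P'}\Bigl[\varphi(X_0(t))\bigl(p_+-p_-+(p_++p_-)X_0(t)\bigr)\Bigr].
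\]
Both $A$ and $\varphi_n$ are $\mathcal G_{i_n}(\infty)$-measurable, so the left side equals $\EE_P[X_{i_n}\ind\{A=\alpha\}\varphi_n]$. This is nonnegative for $\alpha=1$, nonpositive for $\alpha=-1$, and zero for $\alpha=0$. Since $\varphi$ is arbitrary, the same is true, $P'$-almost surely, of
\begin{equation}\label{eq:sign}
p_+-p_-+(p_++p_-)X_0(t).
\end{equation}

Under $P'$, the belief $X_0(0)$ has mean zero and, by (d), is almost surely nonzero. It is therefore not constant, and the case $\alpha=0$ forces $p_+=p_-=0$. Since $\EE_PX_0=0$, both other values of $A$ have positive probability. For these, $(p_+-p_-)/(p_++p_-)=\EE_P[X_0\mid A=\alpha]$. Dividing \eqref{eq:sign} by $p_++p_-$ and letting $t$ vary gives the two inequalities.
\end{proof}

\begin{lemma}\label{lem:certainty}
Under every $P\in\mathcal C$, $|X_0|=1$ almost surely.
\end{lemma}

\begin{proof}
Suppose $\mathcal C$ is nonempty. Then $m$ attains its minimum $m^*$ at some $P^*$, and $m^*>0$ by Lemma~\ref{lem:distant}. That lemma also gives, for every $P\in\mathcal C$,
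\begin{equation}\label{eq:lower}
\EE_P[X_0\mid A=1]\ge m^*,\qquad\EE_P[-X_0\mid A=-1]\ge m^*.
\end{equation}
Suppose $M_+(P^*)=m^*$, the other case being symmetric. Under $P^*$ we have $X_0\le m^*$, so \eqref{eq:lower} implies $X_0=m^*$ on $\{A=1\}$. This is an atom, and Lemma~\ref{lem:agreement} gives $m^*=1$. The claim now follows from \eqref{eq:lower}.
\end{proof}

\subsection{From limits to networks}
\begin{proof}[Proof of Theorem~\ref{thm:large}]
Suppose that for each $n$ some equilibrium on a network of diameter at least $n$ has $\PP(\mathcal L)<1-\varepsilon$. Label the agents on a shortest path of length $n$ by $0,\ldots,n$. Let $P_n$ be the law of the state and their beliefs and actions, with arbitrary constants in the coordinates $i>n$. Distances along this path are distances in the network. By Lemma~\ref{lem:properties}, each of the closed conditions defining $\mathcal C$ holds under $P_n$ for large $n$. So any limit point $P$ belongs to $\mathcal C$. Lemma~\ref{lem:agreement} gives $\EE_{P_n}|X_0(t)|\le1-\varepsilon$ for all $n$ and $t$. Hence $\EE_P|X_0|\le1-\varepsilon$, contradicting Lemma~\ref{lem:certainty}.
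\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:impatient}]
Let $\nu$ be the total variation distance. An agent who always follows her signal has expected loss $(1-\nu)/2$. In equilibrium, therefore, $(1-\delta)\PP(a_j(0)\ne\theta)\le(1-\nu)/2$. Equivalently,
\[
\PP_1(a_j(0)=1)-\PP_{-1}(a_j(0)=1)\ge b:=\frac{\nu-\delta}{1-\delta}>0.
\]
First actions are independent given $\theta$. An agent $i$ with $\Delta$ neighbors can compare the number who play $1$ with the midpoint of its two conditional means. By Hoeffding's inequality she errs with probability at most $e^{-\Delta b^2/2}$, so $\PP(\mathcal L)\ge\EE|X_i|\ge1-2e^{-\Delta b^2/2}$. A network with maximum degree $\Delta$ and diameter $D$ has at most $(\Delta+1)^D$ agents. On a large network, either this bound or Theorem~\ref{thm:large} applies.
\end{proof}

\subsection{Directed networks}\label{app:directed}
Consider a strongly connected directed graph in which each agent observes finitely many others. It is \emph{$L$-locally connected} if, whenever $i$ observes $j$, there is a directed path of length at most $L$ from $j$ to $i$. Diameter now refers to directed distances.

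\begin{proposition}
For each fixed $L$, Theorem~\ref{thm:large} holds for $L$-locally connected graphs.
\end{proposition}

\begin{proof}
Read ``neighbors'' as the agents whom one observes. Properties (a), (b), and (d) are unchanged. Lemma~\ref{lem:agreement} holds on any strongly connected graph: every edge lies on a cycle, so \eqref{eq:imitation} is an equality, and a nonzero sign passes along every edge.

Take a shortest directed path $0,1,\ldots,n$. If $i<j$ can both reach some agent in at most $t$ steps, then $j-i\le(L+1)t$. Thus (c) holds along the path with $(L+1)t$ in place of $2t$. For each $i$, also record the beliefs and actions along a walk of length exactly $L$ from $i+1$ to $i$, repeating an agent if necessary. The recorded processes are indexed by an initial part of a fixed strongly connected graph, a chain of cycles that is preserved by the shift. Define $\mathcal C$ on this graph, imposing (c) only along the path. The proofs of Lemmas~\ref{lem:distant} and~\ref{lem:certainty} and of Theorem~\ref{thm:large} then apply without change.
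\end{proof}

\section{The bounded-diameter construction}\label{app:small}
Fix $D$, and set $k=2D+6$ and $N=k^{D+1}$. We write $G-u$ for the network with agent $u$ removed.

\subsection{Locating the committee}
\begin{lemma}\label{lem:committee}
Suppose $G$ has diameter at most $D$ and more than $N+1$ agents. There are a shortest path $r=x_0,\ldots,x_d=h$ with $0\le d<D$, a set $J$ of $k-d-1$ neighbors of $h$ at distance $d+1$ from $r$, and a division of the agents other than $r$ into inner and outer agents, such that:
\begin{enumerate}[label=(\roman*)]
\item The agents $x_1,\ldots,x_d$ and those in $J$ are inner and have no outer neighbors.
\item If $u$ is inner, then in $G-u$ all but at most $N$ agents are within distance $6D+2$ of $r$.
\item If $u$ is outer, $y$ is a neighbor of $u$, and $z$ belongs to $J$ or has a neighbor in $J$, then $\dist_{G-u}(z,y)\ge\dist_{G-u}(h,y)$.
\end{enumerate}
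\end{lemma}

\begin{proof}
Fix an agent $o$. For $y\ne u$ let $f_u(y)=\dist_{G-u}(o,y)$, with $f_o\equiv\infty$, and let $B_u=\{y\ne u:f_u(y)>5D+2\}$. Note that $|B_o|>N$. Among the agents $u$ with $|B_u|>N$, let $r$ be one farthest from $o$, and write $f=f_r$. Call $u\ne r$ inner if $f(u)>D$, and outer otherwise.

If $u$ is inner, every shortest path from $o$ to $u$ contains $r$, so $u$ is farther from $o$ than $r$ is. Hence $|B_u|\le N$, and a shortest path from $r$ to $o$ avoids $u$. This proves (ii).

Take a breadth-first spanning tree rooted at $r$, and keep only the paths from $r$ to $B_r$. The resulting tree has depth at most $D$ and more than $N$ vertices, so some vertex $h$ has at least $k$ children. Let $x_0,\ldots,x_d$ be the tree path to $h$, and choose $J$ among its children. Each vertex of this tree other than $r$ is within distance $D-1$ of $B_r$ in $G-r$, and so has $f\ge4D+4$. This proves (i).

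For (iii), take any path from $z$ to $y$ in $G-u$. If it contains $r$, then it needs at least $d$ steps to reach $r$, and we can replace these steps by $x_d,\ldots,x_0$. Otherwise $f$ changes by at most one at each step, from $f(z)\ge4D+3$ to $f(y)\le D+1$. The path then visits some $y'$ with $f(y')=2D+1$, after more than $2D$ steps. On a shortest path from $r$ to $y'$, every vertex other than $r$ has $f\ge D+2$ and so differs from $u$. Thus $h$ reaches $y'$ in $G-u$ within $d+D\le2D$ steps. In both cases we obtain a path from $h$ to $y$ that is no longer than the original one.
\end{proof}

The \emph{committee} consists of $x_0,\ldots,x_d$ and $J$, and has $k$ members. Let $v\in\{-1,1\}^k$ be the vector of their recommendations and $\Sigma$ its sum, which is even. The odds of $\theta=1$ given $v$ are $2^\Sigma$.

\subsection{Constants}
Take $\eta\le1/120$. For an agent $u$, let $e$ be the error probability of the best guess given $(s_u,v)$. If $\Sigma=0$, then $e\ge1/3-\eta$. If $\Sigma\ne0$, a nonmember's odds in favor of $\sgn\Sigma$ are at least $4(1-Q_u)/Q_u$. A member's odds are at least $4\min\{q,1/q\}$, where $q=Q_u/(2(1-Q_u))$. So the best guess is $\sgn\Sigma$, and
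\begin{equation}\label{eq:errors}
e\le\tfrac13+2\eta\ \text{ for nonmembers},\qquad e\le\tfrac14\ \text{ for members}.
\end{equation}

Next, condition only on $v_r$ and a nonzero value of $\sgn\Sigma$. The odds in favor of $\sgn\Sigma$ are a weighted mean of $2^{|\Sigma|}$. They strictly exceed four, because $|\Sigma|\ge4$ is possible, and they do not depend on $\eta$. Hence there is a $\gamma>0$ such that, for all small $\eta$ and every nonmember,
\begin{equation}\label{eq:pooled}
\EE[e\mid s_u,v_r,\sgn\Sigma]\le\tfrac13-\gamma\qquad\text{on }\{\Sigma\ne0\}.
\end{equation}

Each signal has a likelihood ratio in $[1/3,3]$. A guess based on at most $N+k+1$ signals therefore errs with conditional probability at least $\rho=1/(1+3^{N+k+1})$. Set
\[
\beta=\min\{\gamma/2,\ \rho/9,\ 1/30\},\qquad w=\tfrac13-\beta,
\]
and fix $\eta\le\beta/4$ small enough for \eqref{eq:pooled}.

Let $c=3^{-k}/6$. Every possible value of $(\theta,v,\sigma_u)$ has probability at least $c$, and so does every possible value of $(\theta,v)$ given $s_u$. Let $\Lambda=(D+2)/c^2$, fix an integer $R\ge4(3D+\Lambda+3)$, and set
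\[
t_1=R+D,\qquad t_2=t_1+1+2D.
\]
All these constants depend only on $D$. Finally, choose $T=T(\delta)$ so that
\[
w_\delta:=\tfrac12\bigl(1-\delta^{T-t_1-1}\bigr)\longrightarrow w\qquad\text{as }\delta\to1.
\]
Then $T\to\infty$. Below, $o(1)$ denotes a term that vanishes as $\delta\to1$, uniformly over networks, agents, and signals. The \emph{loss from date $\tau$} is \eqref{eq:loss} with time restarted at $\tau$. Moving $\tau$ by $j$ dates changes it by at most $j(1-\delta)$.

\subsection{Strategies}
The \emph{default} action at date $t$ is $(-1)^t$. For a vector of votes, one for each member, the \emph{script} specifies the following actions before $T$.
\begin{itemize}
\item At dates $0,\ldots,R-1$, each $x_j$ plays her vote.
\item At dates $R,\ldots,t_1-1$, each $x_j$ with $0<j<d$ copies the previous action of $x_{j-1}$.
\item At date $t_1$, each agent in $J$ plays her vote.
\item Every other action is the default.
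\end{itemize}
Each entry of a script is either a fixed sign or a particular vote. The copying ensures that $h$ has seen every vote once date $t_1$ is over.

An agent is \emph{waiting} at date $t\le T$ if the earlier actions of herself and her neighbors agree with the script of some tied vote. A waiting agent follows the script before $T$, using her recommendation as her vote. An agent who first ceases to wait at date $t$ \emph{stops}, and plays a constant action from then on. If $t\le t_1+1$, this action is the majority of the votes she has seen, or $1$ if that is not well defined. If $t>t_1+1$, it is the opposite of the default at date $t-1$. Agents who are waiting at $T$ continue as in Lemma~\ref{lem:continuation} below.

Consider the path of play. Nobody stops before $t_1+1$, since the first $d+1$ votes can be completed to a tie. This remains possible when one further vote is fixed, because $d+2\le k/2$. If $\Sigma=0$, nobody ever stops. If $\Sigma\ne0$, let $E$ be the set of agents who stop at $t_1+1$. It contains $h$, and each of its agents belongs to $J$ or has a neighbor in $J$. Each has seen more than $k/2$ votes for $\sgn\Sigma$, and plays that action.

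A constant action departs from the default within two dates. So an agent at distance $j$ from $E$ stops by $t_1+1+2j$, at a date determined by $j$ and $\sgn\Sigma$, and also plays $\sgn\Sigma$. Thus everyone plays $\sgn\Sigma$ from date $t_2$ on. All $k$ recommendations are wrong with probability $3^{-k}$, so it remains only to verify that these strategies form an equilibrium.

\subsection{Play after a tie}
Consider the game that starts at $T$, conditional on $\Sigma=0$. An agent's type consists of her signal and the votes she has seen.

\begin{lemma}\label{lem:continuation}
For fixed $\delta$ and sufficiently many agents, this game has an equilibrium in which almost every type of every agent has expected loss at most $\Lambda(1-\delta)$.
\end{lemma}

\begin{proof}
Renumber the dates from zero. Let $g$ be an agent of maximum degree, and call her neighbors outside the committee the \emph{poll}. As the number of agents grows, so does the poll, and the probability $\varepsilon$ that its majority recommendation is wrong tends to zero.

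First restrict each agent in the poll to play her recommendation at date zero. We use the following theorem (\citealp{Balder1988}; see also \citealp{MW1985}). A Bayesian game with finitely many players and compact metric action sets has an equilibrium in behavioral strategies if payoffs are bounded, measurable in types, and continuous in actions, and the law of the types is absolutely continuous with respect to the product of its marginals. Here an action is a \emph{plan}, which assigns a choice to each finite history at which the agent is unrestricted. Plans form a compact metric space, and discounting makes losses continuous. Types have a joint density with respect to a product of counting and Lebesgue measures. So the restricted game has an equilibrium.

Agent $g$ could follow the poll from date one on, so $\PP(a_g(1)\ne\theta)\le\varepsilon/(1-\delta)$. An agent at distance $j\ge1$ from $g$ could repeat, from date $j+1$ on, the date-$j$ action of a neighbor closer to $g$. By induction, her expected loss from date $j+1$ is at most $\varepsilon/(1-\delta)^j$, and her error probability at that date is at most $\varepsilon/(1-\delta)^{j+1}$. For small $\varepsilon$, every agent's expected loss is thus at most $(D+2)(1-\delta)$.

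Fix $\sigma_u$ and the votes that $u$ has seen. These data have probability at least $c$. The expected loss of a plan is a weighted sum of its expected losses given $(\theta,v)$, and only the weights depend on $Q_u$. The weights lie in $[c,1]$ on a support that does not depend on $Q_u$. Optimal losses at two accuracies therefore differ by a factor of at most $1/c$. This gives the bound $(D+2)(1-\delta)/c^2$ for each type.

Finally, the restriction does not bind. A tied vote is equally likely in the two states, so an agent $u$ in the poll assigns probability $Q_u$ to $\theta=\sigma_u$. Her first action does not affect what she knows at date one. Let $e_1$ be her least attainable error probability at that date. Any plan that starts with $-\sigma_u$ has expected loss at least $(1-\delta)(Q_u+\delta e_1)$. She could instead play $\sigma_u$, then her best guess, and then $a_g(1)$ forever. Given $(\theta,v,\sigma_u)$, the action $a_g(1)$ is independent of $Q_u$, so this plan has expected loss at most
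\[
(1-\delta)(1-Q_u+\delta e_1)+\frac{\varepsilon}{c(1-\delta)}.
\]
This is strictly smaller when $\varepsilon$ is small.
\end{proof}

\subsection{Incentives}
\begin{proof}[Proof of Theorem~\ref{thm:small}]
Fix an agent $u$, and let all others play as prescribed. It suffices to consider pure deviations. Play before $T$ is then determined by $(s_u,v)$, where $v$ still denotes the true recommendations. Later actions can convey further information only about the agents who are waiting at $T$. We begin with three observations, each conditional on $(s_u,v)$.

\begin{enumerate}[label=(\Alph*)]
\item Say that $u$ is \emph{cut off} if none of her neighbors is waiting at $T$. Her error probability is then at least $e$ at every date. She is cut off whenever her actions before $T$ fit no script.
\item If she is not cut off, she plays the default at all dates strictly between $t_1$ and $T$. Her loss from $t_1+1$ is then at least $w_\delta-(1-\delta)$. If, in addition, at most $N$ others are waiting at $T$, it is at least
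\[
w_\delta-(1-\delta)+(1-2w_\delta)\rho\ge\tfrac13+2\beta-o(1).
\]
\item Suppose $u$ is inner, $u\notin\{x_0,\ldots,x_j\}$, and $x_j$ has stopped by $t_1+1$. Stopping spreads through $G-u$ at a rate of at least one step every two dates. By Lemma~\ref{lem:committee}(ii), at most $N$ others are waiting at $T$ when $\delta$ is close to one.
\end{enumerate}

Now consider her prescribed strategy. If $\Sigma\ne0$, her error probability is $e$ from the date she stops. If $\Sigma=0$, Lemma~\ref{lem:continuation} bounds her expected loss from any date in $[t_1+1,T]$, given her type, by
\begin{equation}\label{eq:tie}
w_\delta+(\Lambda+1)(1-\delta).
\end{equation}

We classify deviations by the history at which $u$ first departs from her strategy. If she is still waiting at $T$, Lemma~\ref{lem:continuation} shows that she cannot gain. Four cases remain.

\medskip\noindent\emph{Case 1: she has stopped.} Then $\Sigma\ne0$. We compare losses from her stopping date, which lies in $[t_1+1,t_2]$. By (A), she gains nothing when she is cut off. Suppose she is not. If she is a member, her loss is at least $w-o(1)>1/4\ge e$. If she is an inner nonmember, (C) applies with $x_j=h$, and her loss is at least $1/3+2\beta-o(1)>e$ by (B) and \eqref{eq:errors}.

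Suppose she is outer. As long as she plays the default, a neighbor $y$ stops at a date determined by $\sgn\Sigma$ and $\dist_{G-u}(E,y)$. By Lemma~\ref{lem:committee}(iii), this distance is $\dist_{G-u}(h,y)$, whatever the votes. By part (i) of that lemma, the only vote she can see is $v_r$. Hence $(s_u,v_r,\sgn\Sigma)$ determines both her information when she stops and whether she plays the default until $T$. If she does not, she is cut off. If she does, her loss is at least $w-o(1)$, whereas \eqref{eq:pooled} bounds her prescribed loss by $w-\beta$.

\medskip\noindent\emph{Case 2: she is waiting at a date in $[t_2,T)$.} Then $\Sigma=0$. A deviation cuts her off and gives a loss of at least $1/3-\eta$. This exceeds \eqref{eq:tie} for $\delta$ close to one.

\medskip\noindent\emph{Case 3: she is waiting before $t_2$, and the deviation is not a false vote at date zero.} Let $\ell=e$ if $\Sigma\ne0$ and $\ell=w$ if $\Sigma=0$. Conditional on her information, her prescribed loss is at most $\EE[\ell]+o(1)$, and a tie has probability at least $c$. We claim that the deviation gives a loss of at least $e-o(1)$ when $\Sigma\ne0$, and at least $1/3-\eta-o(1)$ when $\Sigma=0$. It then costs at least $c(\beta-\eta)-o(1)>0$.

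If she abandons a prescribed default or changes her vote before date $R$, she is cut off, and the claim follows from (A). There are two other possibilities: $u=x_j$ copies incorrectly, or $u\in J$ votes falsely. In both she is a member, so (A) and (B) give a loss of at least $\min\{e,w\}-o(1)=e-o(1)$ when $\Sigma\ne0$. Let $\Sigma=0$. An incorrect copy makes $x_{j-1}$ stop. A false vote makes $h$ stop, since $h$ then sees a majority. In either case (C) applies, and her loss is at least $\min\{e,1/3+2\beta\}-o(1)\ge1/3-\eta-o(1)$.

\medskip\noindent\emph{Case 4: $u=x_j$ votes falsely at date zero.} Condition on her signal. For a member, $\ell=\min\{e,w\}$, so her loss is at least $\ell-o(1)$ for every $v$.

Suppose that, for some $v$, she changes her false vote before date $R$. This depends only on the votes of $x_0,\ldots,x_d$, so it also happens for some tied $v$. She is cut off for that $v$, and the deviation again costs at least $c(\beta-\eta)-o(1)$.

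Otherwise she plays $-\sigma_u$ at the first $R$ dates, at an expected cost of $(1-\delta^R)(2Q_u-1)$. She gains at most $(D+1)(1-\delta)$ at dates $R,\ldots,t_1$. From $t_1+1$, her expected loss is at least $\EE\min\{e,w_\delta\}-(1-\delta)$. Her prescribed loss from that date is at most $\EE\min\{e,w_\delta\}+(2D+\Lambda+1)(1-\delta)$. The total gain is therefore at most $(3D+\Lambda+3)(1-\delta)\le R(1-\delta)/4$. Since $2Q_u-1\ge1/3-2\eta>1/4$, the cost exceeds the gain for $\delta$ close to one.

\medskip
Choose $\delta_0$ so that all these comparisons hold. For each $\delta>\delta_0$, the strategies form an equilibrium once the network is large enough for Lemmas~\ref{lem:committee} and~\ref{lem:continuation}.
\end{proof}

\section{The star}\label{app:star}
\begin{proof}[Proof of Proposition~\ref{prop:star}]
Write $b_t$ for the center's action at date $t$. Designate four leaves as early voters and four as late voters. At date zero, early voters play their recommendations and all other leaves play $-1$. At date one, late voters play their recommendations and all other leaves play $b_0$. Every leaf plays $b_1$ at date two and $b_2$ thereafter. A leaf who has deviated at date zero or one subsequently plays a best response. Leaves use Bayes' rule, and draw no inference from actions of the center that have probability zero.

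The center always plays his best guess. He takes votes to be truthful, with one exception. The first time a leaf fails, at date zero or one, to play a prescribed action $a$ that does not depend on her signal, he concludes permanently that her signal is $(\sigma,Q)=(a,2/3)$. He draws no inference from actions after date one. These beliefs obey Bayes' rule wherever it applies. Under them, his actions do not affect what he learns, so his strategy is optimal at every history. For small $\eta$, on the path of play, $b_0$ is his recommendation, $b_1$ is the majority of five recommendations, and $b_t$ is the majority of nine for all $t\ge2$.

\emph{Dates $t\ge2$.} A leaf no longer influences the center, so she should play her best guess. Suppose she has not deviated at the first two dates. Whatever the values of $(b_0,b_1)$, the margin among the five recommendations is at least one and may be three. The same is true of the nine, whatever the values of $(b_0,b_1,b_2)$. The odds in favor of the relevant majority thus exceed two by an absolute constant. For small $\eta$ they outweigh the signal of a leaf who is not included in the count. A leaf who is included has odds of at least $2-O(\eta)$. In both cases the prescribed action is optimal.

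\emph{Dates zero and one.} Consider a leaf who deviates for the first time. At date one she knows only her signal and $b_0$. At date two she can know at most her signal, the center's signal, and the early votes. Later she can know at most these and the late votes. At each date $t\ge1$, her error probability without the deviation is within $O(\eta)$ of that of the best guess given all this information. Indeed, her action follows the majority of the recommendations involved, including her own, unless they are tied. So a deviation gains at most $1-\delta$ at date zero and $O(\eta)$ afterward.

Say that she is \emph{miscounted} if, from date two on, the center attributes to her the opposite of her recommendation. Suppose this happens for some value of $b_0$. Take her recommendation to be $1$, the other case being symmetric. Fix the center's signal and the other early votes so that these recommendations sum to $0$ or $1$, which is possible for either $b_0$. Let $S$ be the sum when the other late votes are added.
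\begin{itemize}
\item If she is a voter, $S$ can be $0$ or $-2$. The center plays $-1$ from date two in both cases, while the true totals are $1$ and $-1$.
\item If she is not a voter, $S$ can be $1$ or $-3$. The center plays $-1$ from date two in both cases when his accuracy lies on the appropriate side of $2/3$, while the true totals are $2$ and $-2$.
\end{itemize}
She cannot distinguish the two cases, and each has probability bounded below by an absolute constant. At every date $t\ge3$, her error probability therefore exceeds that of the best guess above by an absolute constant $\kappa>0$. The deviation costs at least $\delta^3\kappa-(1-\delta)-O(\eta)$.

If she is never miscounted, her first deviation was to play against her own recommendation, either at date zero or at date one when $b_0$ agreed with it. This costs at least $(1-\delta)/4-O(\eta)$. Both costs are positive when $\delta$ is close to one and $\eta$ is small relative to $1-\delta$.
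\end{proof}

\end{document}
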